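# The effective resistance of uniform infinite planar maps is of order log r

Claude

*Autonomous unpublished manuscript*

**Abstract.** Budzinski and Lehéricy proved that, in the uniform infinite half-plane map, the resistance from the root to the complement of the hull of radius $r$ is at least $c\log r$. They expected this to be sharp. We prove the matching almost sure upper bound. We also prove both bounds for the full-plane uniform infinite map and quadrangulation.

## 1. Introduction

In a rooted infinite graph $(G,\rho)$, let $B_r$ be the ball of radius $r$. The hull $B_r^\bullet$ is the union of $B_r$ and the finite components of its complement. All edges have unit conductance, $R_G$ denotes effective resistance, and
$$R_r(G)=R_G(\rho,G\setminus B_r^\bullet).$$

Colour the vertices of a quadrangulation $Q$ properly in black and white, with the root white. Let $M(Q)$ be the map formed by the white diagonals of the inner faces. The uniform infinite planar map (UIPM) is the image under $M$ of the uniform infinite planar quadrangulation (UIPQ) [MN]. Let $H_\infty$ be the uniform infinite half-plane quadrangulation with simple boundary. The uniform infinite half-plane map (UIHPM) is $M(H_\infty)$ with the finite pieces hanging at boundary pinch points removed. It is rooted at the vertex closest to the old root [BL].

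### Previous results

- Budzinski and Lehéricy [BL] proved that almost surely $R_r(\mathrm{UIHPM})\ge c\log r$ for large $r$. Their Section 6 raises three further problems: upper bounds, tightness of the resistance across a Boltzmann block, and the full-plane UIPM.
- The UIPQ and UIPM are recurrent, by Gurel-Gurevich and Nachmias [GN]. As noted in [BL], that method is expected to give only a lower bound of order $\log\log r$, because degrees are unbounded.
- Gwynne and Miller [GM] proved polylogarithmic upper bounds for the uniform infinite triangulation and other maps that can be coupled to mated-CRT maps. These do not include the three models above.
- Recent preprints give scaling limits for random walk on tree-weighted and FK–Ising maps [H, O1, O2]. Another announces the conformal scaling limit of spherical FK maps with $0<q<4$, a range containing uniform maps [O3]. These are limit theorems for finite maps, and we do not use them.

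To my knowledge, an $O(\log r)$ upper bound was not known for any of the three models, and a $c\log r$ lower bound was not known for the UIPM or UIPQ.

### New results

**Theorem 1.** There are constants $0<c<C<\infty$ such that, if $G$ is the UIHPM, the UIPM or the UIPQ, then almost surely
$$c\log r\le R_r(G)\le C\log r\qquad\text{for all large }r.$$
For the UIPM and UIPQ, also $c\log r\le \mathbb E R_r(G)\le C\log r$ for all $r\ge2$.

The lower bound for the UIHPM is the theorem of [BL]. All other assertions are proved here. We also settle the tightness problem.

**Theorem 2.** Let $D$ be a critical Boltzmann quadrangulation with simple boundary of length $2p$, and let $0<\delta\le1$.

1. If $I,J$ are fixed disjoint boundary arcs with at least $\delta p$ edges each, then $\mathbb P(R_D(I,J)>t)\le C\delta^{-1/4}e^{-ct}$.
2. Cut the boundary into four arcs of odd lengths, each at least $\delta p$. Let $R$ be the resistance in $M(D)$ between the white vertices of two opposite arcs. Then $\mathbb ER+\mathbb ER^{-1}\le C\log(2/\delta)$.

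We do not prove that $R_r/\log r$ converges, and we do not treat triangulations.

### Method

Section 3 explores the map along a random walk, in rounds that each use up a bounded amount of resistance. A reflection symmetry and a count of chords bound the number of rounds. Section 4 passes from boundary arcs to interior points. Section 5 shows, by local surgery, that electrical energy does not concentrate at vertices of large degree. This compares our maps with a bounded-degree network at the cost of a constant factor.

Peeling along a walk is due to Benjamini and Curien [BC]. Curien [Cu] used peeling to probe conformal structure. Combining symmetry, duality and gluing of crossings for resistances follows [BDG, BL]. The lower bound for bounded-degree graphs is from [GN], which builds on work of Benjamini and Schramm.

Throughout, $c,C$ are positive universal constants that may change from line to line.

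## 2. Preliminaries

### 2.1 Networks

Write $\mathcal E(f)=\sum_e(\nabla_ef)^2$, and set $R_G(A,B)=0$ if $A$ meets $B$. In a finite connected graph, the *potential from $A$ to $B$* is the function $g$ that equals $0$ on $A$, equals $R=R_G(A,B)$ on $B$, and is harmonic elsewhere.

The gradient of $g$ is a unit flow. So for almost every $s\in(0,R)$, the sum of $|\nabla_eg|$ over the edges crossing level $s$ is $1$. With Cauchy–Schwarz on each edge, this gives
$$|\nabla_eg|\le1,\qquad \mathcal E(\phi\circ g)\le\int\phi'(s)^2\,ds\quad\text{for Lipschitz }\phi. \tag{1}$$
Let $\phi$ be truncation to $[s,s']$, and use $|\nabla(\phi\circ g)|$ in the extremal length formula for resistance. For any subgraph $H$ we obtain
$$s'-s\le R_H(A',B') \tag{2}$$
whenever every path from $A'$ to $B'$ in $H$ meets both $\{g\le s\}$ and $\{g\ge s'\}$.

**Lemma 3.** For $0\le i\le k$, let $\Gamma_i$ be the family of paths from $A_i$ to $B_i$ in a connected subgraph $H_i$. Suppose that $A_0\subset A$, that $B_k\subset B$, and that every path of $\Gamma_i$ meets every path of $\Gamma_{i+1}$. Then $R_G(A,B)\le\sum_iR_{H_i}(A_i,B_i)$.

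*Proof.* Put $s_{-1}=0$ and $s_i=\min_{\gamma\in\Gamma_i}\max_\gamma g$, so that $s_k=R$. Each path of $\Gamma_i$ meets $\{g\le s_{i-1}\}$ and $\{g\ge s_i\}$. Sum (2) over $i$. ∎

We also use the following result.

**[GN, Lemma 3.6].** Let $G=(V,E)$ be a finite planar graph with degrees at most $4$, and let $k\ge2$. For all but a fraction $Ck^{-1/3}\log k$ of the vertices $x$, there is a set $U$ with $\#U\le Ck$ and $R_G(x,V\setminus U)\ge c\log k$.

Loops and multiple edges only affect the constants.

### 2.2 Boltzmann disks

A *disk* is a finite quadrangulation with simple boundary. Let $|D|$ be its number of inner faces and $m(D)$ its number of inner vertices, and put $w(D)=12^{-|D|}$. The Boltzmann law $\mathbb P_p$ gives mass $w(D)/Z_p$ to each boundary-rooted disk of half-perimeter $p$. For $p=1$ the trivial one-edge disk is allowed. This law is invariant under rotations and reflections of the boundary, and $Z_p\asymp(9/2)^pp^{-5/2}$ [BL, §1.1].

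By [BF, Theorem 1.2], the number of quadrangulations with $m$ inner vertices and $h$ vertex-disjoint, simple, rooted, labelled boundaries of lengths $2p_1,\dots,2p_h$ is
$$\frac{3^k(3b+2k-1)!}{m!\,(3b+k)!}\prod_{i=1}^h2p_i\binom{3p_i}{p_i},\qquad b=\sum p_i,\quad k=h+m-2. \tag{3}$$
Put $a_p=(2/3)^p\binom{3p}p\asymp(9/2)^pp^{-1/2}$. The Catalan identity $\sum_m\frac{j(2m+j-1)!}{m!(m+j)!}4^{-m}=2^j$ gives
$$Z_p\,\mathbb E_pm=\tfrac23a_p,\qquad \sum_{\text{annuli with }p_1=p_2=p}w=\tfrac23\,p\,a_p^2. \tag{4}$$
Using $\binom Nj\le2^N/\sqrt N$ in (3) gives $\mathbb P_p(m=n)\le Cp^3n^{-5/2}$. Hence
$$\mathbb E_pm\asymp p^2,\qquad \mathbb E_pm^{4/3}\le Cp^{8/3}. \tag{5}$$

A nontrivial disk has $m+p-1$ inner faces and $2m+p-2$ inner edges. Let $\mathbb P^v_p$ and $\mathbb P_p^e$ be the laws proportional to $w$ on disks with a marked inner vertex $v$, respectively a marked oriented inner edge $e$. Both normalising constants are of order $a_p$.

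Take two boundary vertices at boundary distance $y$. Cutting along an edge that joins them produces two disks with $p_1+p_2=p+1$. So, for odd $y$,
$$\mathbb E_p\#\{\text{edges joining them}\}=Z_{p_1}Z_{p_2}/Z_p\asymp y^{-5/2}. \tag{6}$$
For every $y\ge1$,
$$\mathbb E_p\#\{\text{inner faces incident to both}\}\le Cy^{-5/2}. \tag{7}$$
For odd $y$ this follows from (6). For even $y$, draw a path of length two across the face and cut along it. This gives the bound $12Z_{p_1}Z_{p_2}/Z_p$ with $p_1+p_2=p+2$.

*Peeling* a boundary edge reveals the adjacent inner face. It leaves one, two or three holes, whose half-perimeters sum to $p+1$. These holes contain independent Boltzmann disks. This Markov property holds at stopping times of any exploration that uses only revealed information and independent randomness [AC, BL].

Under a marked law, we keep the hole whose interior contains the mark. The new half-perimeter is set to $0$ if the mark lies on the revealed face. Under $\mathbb P^v_p$, the new half-perimeter equals $q\in[1,p+1]$ with probability
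$$\omega_{p-q}\frac{a_q}{a_p}\asymp(p-q+2)^{-5/2}(p/q)^{1/2}. \tag{8}$$
Here $\omega_{-1}=\frac1{12}$, and $\omega_j=\frac1{12}\big(4Z_{j+1}+3\sum_{i+i'=j+1}Z_iZ_{i'}\big)$ for $j\ge0$. The same order of magnitude holds under $\mathbb P_p^e$.

### 2.3 Patches and the UIPQ

Write $\mathbb P_\infty$ for the law of the UIPQ. We use these known facts.

- It is one-ended. Its law is invariant under reversing the root edge and under re-rooting at a uniform edge out of $\rho$. The degree of $\rho$ has an exponential tail [BC].
- $\mathbb E_\infty\#B_r\le Cr^4$, and $r^{-4}\#B_r$ converges in law to a positive variable [CD, Me, LM].

A *patch* of a disk or of the UIPQ is a finite nonempty set of inner faces such that both it and its complement are connected in the dual. The complement includes the outer face, if there is one. By bond–cycle duality, a patch is a disk. A finite dual-connected set of faces is *filled* to a patch by adding all complementary components except the outer or infinite one.

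A *marked disk* is a nontrivial disk with a distinguished oriented edge. Let $F$ be one, of half-perimeter $k$. Letting $m\to\infty$ in (3) gives
$$\mathbb P_\infty(F\text{ occurs as a patch marked at the root})=w(F)\pi_k,\qquad \pi_k=ka_k/2. \tag{9}$$
Summing (9) over the outcomes of adding one face and filling gives $\sum_q\omega_{p-q}\pi_q=\pi_p$. By (8), **the half-perimeter is a martingale under $\mathbb P_p^v$**.

We now grow patches from an oriented edge with origin $\rho$. Start by filling the face on its left. At each step, choose a boundary edge at a boundary vertex closest to $\rho$, add the face across that edge, and fill. Ties are broken by a rule depending only on the current marked patch. In a disk, stop if the outer face would be added.

The half-perimeter increases by at most $1$ per step. In the UIPQ it increases with conditional probability at least $c$, by (9). So for $k\ge2$ the first patch $K_k$ of half-perimeter $k$ exists almost surely. If $d_k$ is the distance from $\rho$ to $\partial K_k$, then
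$$B_{d_k}\subset K_k,\quad\text{and each vertex of }\partial K_k\text{ is within distance }d_k+2\text{ of }\rho\text{ in }K_k. \tag{10}$$
The second statement holds because each boundary edge is a side of an added face, and the distance to the boundary never decreases.

If a possible value $F$ of $K_k$ occurs as a patch at the starting edge, in any map, then the procedure returns $F$. Gluing annuli around $F$ and using (4) and (9), we get
$$\mathbb P_\infty(K_k=F)=w(F)\pi_k\le C\,\mathbb P_k^e(K_k=F). \tag{11}$$

## 3. Resistance between boundary arcs

Arcs are closed. We write $|I|$ for the number of edges of an arc and $\#I$ for its number of vertices. For disjoint arcs $I,J$ of a disk $D$, the two arcs joining them are the *sides*. Let $g$ be the potential from $I$ to $J$, and let $R=R_D(I,J)$.

**Lemma 4.** Let $U\subset(0,R)$ be an interval and $h$ a function on the vertices. Suppose that, for almost every $s\in U$, the oscillation of $h$ over the endpoints of the edges crossing level $s$ of $g$ is at least $\alpha$. Then $\alpha^2|U|\le49\,\mathcal E(h)$.

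*Proof.* By the maximum principle, $\{g<s\}$ and $\{g>s\}$ are connected. So the edges crossing level $s$ form a simple dual cycle. This cycle contains an edge of each side, and apart from its one passage through the outer face it runs through inner faces.

Let $h_e$ be the sum of $|\nabla h|$ over the at most seven edges of the inner faces adjacent to $e$. Then $\sum_{e\text{ crossing }s}h_e\ge\alpha$ and $\sum_eh_e^2\le49\mathcal E(h)$. Let $u_e$ be the measure of the set of levels in $U$ crossed by $e$. By (1), $\sum u_e^2\le|U|$. Integrating over $s$ gives
$$\alpha|U|\le\sum_eu_eh_e\le7\sqrt{|U|\,\mathcal E(h)}.\qquad∎$$

**Lemma 5.** Let $I,T$ be fixed arcs whose two sides both have $k\ge1$ edges, with $|I|,|T|\ge k$. Then $\mathbb P_p(R_D(I,T)\le7)\ge1/2$.

*Proof.* Assume $|I|\le|T|$. Let $[x_2,x_3]$ be a side with $x_2\in I$. Let $[x_1,x_2]\subset I$ have $k$ edges, and let $x_4$ be antipodal to $x_2$. Since $p\le k+|T|$, we have $[x_3,x_4]\subset T$. Put
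$$R'=R_D([x_1,x_2],[x_3,x_4]),\qquad R''=R_D([x_2,x_3],[x_4,x_1]).$$
Apply Lemma 4 to the potential for $R'$, with $h$ the unit voltage for $R''$. It gives $R'R''\le49$. The reflection fixing $x_2$ and $x_4$ shows that $R'$ and $R''$ have the same law. So $R'\le7$ with probability at least $1/2$, and $R_D(I,T)\le R'$. ∎

**Lemma 6.** In any disk, let $100\le g(x)\le R-100$. With probability at least $1/4$, simple random walk from $x$ visits both sides before leaving $\{|g-g(x)|<100\}$.

*Proof.* Fix a side and a vertex $y$ with $50\le g(y)\le R-50$. Let $h(z)$ be the probability that the walk from $z$ is outside $\{|g-g(y)|<50\}$ no later than its first visit to that side. It suffices to show that $h(y)\le1/2$, and then apply this twice.

Let $\eta$ be the function of $g$ that equals $1$ when $|g-g(y)|\le25$, equals $0$ when $|g-g(y)|\ge50$, and is linear in between. Since $h$ is harmonic wherever $\eta^2h\ne0$, (1) gives
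$$\mathcal E(\eta h)=\mathcal E(h,\eta^2h)+\sum_{e=zz'}h(z)h(z')(\nabla_e\eta)^2\le\mathcal E(\eta)\le2/25.$$

Suppose $h(y)>1/2$. By the maximum principle, some path from $y$ leaves the band with $h>1/2$ throughout. It crosses all levels in an interval $U$ of length $24$ with endpoint $g(y)$. Each of these levels is also crossed by an edge of the chosen side, where $h=0$. On all these edges $\eta=1$. Lemma 4 gives $6\le98/25$, a contradiction. ∎

**Proposition 7.** Let $I,J$ be fixed disjoint arcs with $1\le|I|\le n$ and $|J|\ge n/20$, whose sides have at most $n$ edges each. Then
$$\mathbb P_p(R_D(I,J)>t)\le C(n/|I|)^{1/4}e^{-ct}.$$

*Proof.* **Step 1: rounds.** We peel $D$, keeping the hole $D_t$ adjacent to $J$ and revealing the other holes. The exploration *terminates* when a revealed face touches $J$.

Until then, let the *active arc* $I_t$ be the smallest arc of $\partial D_t$ that avoids $J$ and contains the vertices of $\partial D_t$ lying in $I$ or on revealed faces. We only peel edges with an endpoint in $I_t$. So $I_{t+1}$ consists of the surviving part of $I_t$ and the newly exposed edges. The rest of $\partial D_t$, the *inactive arc*, is a shrinking arc of $\partial D$. Every path from $I$ to $D_t$ meets $I_t$. In particular, $R_D(I,I_t)$ is determined by the revealed part.

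In one *round*, run a simple random walk on $D$ from a vertex of $I$. Whenever the walker lies in $D_t$, it lies in $I_t$, and we peel at its position until it no longer lies in $D_t$. All edges at the walker are then known, and it takes its next step. The round ends as soon as the exploration terminates or $R_D(I,I_t)>7$.

If the exploration has not terminated, we are left with a Boltzmann disk $D'$ with arcs $I',J$. The next round is run in $(D',I',J)$ with a new walk.

**Step 2: the cost of a round.** Let $\xi$ be $2$ plus the maximum of $g$ along the walk during the round. Every revealed face is incident to a visited vertex, so $g\le\xi$ on these faces and on $I'$. By (2),
$$R_D(I,J)\le\xi+R_{D'}(I',J), \tag{12}$$
where the last term is omitted on termination.

Suppose the walk has gone from one side to the other within $\{g>7\}$, and the vertices of this crossing have been removed from $D_t$. Then $g>7$ on $D_t$. Otherwise, since $\{g\le7\}$ and $D_t$ are both connected, some path from $I$ to $J$ would avoid the crossing, contradicting planarity. Hence $R_D(I,I_t)>7$ by (2), and the round has ended.

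Apply Lemma 6 at the first visits to $\{g\ge110j\}$, for $j\ge1$. Each time, with probability at least $1/4$, level $110(j+1)$ is not reached during the round. So $\xi$ has a uniform exponential tail, even conditionally on the whole disk and all earlier rounds.

**Step 3: progress.** After $i$ rounds, let $\ell_i$ and $b_i$ be the lengths of the active and inactive arcs. Put $\kappa_i=\min(\ell_i,n)$, and $\kappa_i=\infty$ after termination. In what follows $\ell_0\ge1$ may be arbitrary, so the estimates can be restarted after any round.

Let $k=\min(\ell_0,\lfloor b_0/3\rfloor)\ge\kappa_0/100$. Let $T$ be the arc of vertices at boundary distance at least $k$ from $I$. By Lemma 5, $R_D(I,T)\le7$ with probability at least $1/2$. While $T\subset D_t$, we have $R_D(I,I_t)\le R_D(I,T)$. So on this event the round either terminates the exploration or removes a vertex of $T$. Thus
$$\mathbb P(\text{termination, or }b_{i+1}\le b_i-\kappa_i/100\mid\text{first }i\text{ rounds})\ge1/2. \tag{13}$$

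**Step 4: the active arc is rarely short.** We claim that, for $x>0$ and $1\le s\le2n$,
$$\mathbb P(\exists i:\ \kappa_i\le x,\ \ell_0+b_0-b_i\ge s)\le C(x/s)^{1/2}. \tag{14}$$
We may assume that $x$ is an integer in $[1,n/160]$.

Consider pairs of vertices of the initial inactive arc, one within $2n$ steps of each end. Require that the arc between them containing $I$ has length $y\ge s$, and that the other arc has length at least $n/40$. Let $N$ count the edges of $D$ joining such pairs. There are $O(n)$ possible values of $y$, and $O(\min(y,n))$ pairs for each. By (6),
$$\mathbb EN\le C\sum_y\min(y,n)^{-3/2}\le Cs^{-1/2}.$$

Stop at the first $i$ as in (14). Take one vertex between $1$ and $2x$ steps beyond each end of the active arc. All these pairs are of the kind counted by $N$. Among them, $2x^2$ have opposite colours, and each pair is at boundary distance at most $5x$ in the remaining Boltzmann disk. By (6), the conditional expectation of $N$ is at least $cx^{-1/2}$. This proves (14).

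**Step 5: the number of rounds.** Taking $s=\kappa_0$ in (14) gives
$$\mathbb P(\inf_i\kappa_i\le\varepsilon\kappa_0)\le C\sqrt\varepsilon. \tag{15}$$
By (13) and (15), there is $B=B(\varepsilon)$ such that, with probability at least $1-C\sqrt\varepsilon$, either the exploration terminates within $B$ rounds or $b_0-b_B\ge\varepsilon^{-2}\kappa_0$. The latter requires $\varepsilon^{-2}\kappa_0\le2n$. Applying (14) again gives
$$\mathbb P(\kappa_B\le\kappa_0/\varepsilon)\le C\sqrt\varepsilon.$$

By (15), the variables $(\kappa_0/\kappa_B)^{1/4}$ are uniformly integrable over all $B$ and all initial states. Taking $\varepsilon$ small, we get a universal $B$ with $\mathbb E(\kappa_0/\kappa_B)^{1/4}\le1/2$. Iterating,
$$\mathbb P(\text{more than }jB\text{ rounds})\le\mathbb E(n/\kappa_{jB})^{1/4}\le2^{-j}(n/|I|)^{1/4}.$$
By Step 2, the first $jB$ costs sum to more than $Cj$ with probability at most $2^{-j}$. Now iterate (12). ∎

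**Proof of Theorem 2(1).** Let $N=2p$. Since $R_D(I,J)\le N$, we may assume $N$ is large. Shrink $I$ and $J$, if necessary, to $\lfloor N/10\rfloor$ edges. In the longer side place disjoint arcs $A,T,B$, in this order, each with at least $N/20$ edges. By planarity and Lemma 3,
$$R_D(I,J)\le R_D(I,T)+R_D(A,B)+R_D(T,J).$$
Apply Proposition 7 with $n=N$ to each term. ∎

**Corollary 8.** There are a constant $C_0$ and a variable $X(D)\ge0$ such that, for all arcs $I,J$, including single vertices,
$$R_D(I,J)\le X(D)+C_0\log\frac{2p}{\min(\#I,\#J)}.$$
Moreover, $X$ has an exponential tail under $\mathbb P_p$ and $\mathbb P^v_p$, uniformly in $p$.

*Proof.* Let $X$ be the smallest such nonnegative number. By (1) and (2), enlarging a one-vertex arc to an edge lowers the resistance by at most $1$. So Theorem 2(1) extends to single vertices.

For each dyadic $\ell\le2p$, choose $O(p/\ell)$ arcs with at least $\ell/2$ vertices, such that every arc with at least $\ell$ vertices contains one of them. A union bound gives
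$$\mathbb P_p(X>t)\le C\sum_\ell(p/\ell)^{9/4}e^{-ct-cC_0\log(p/\ell)}\le C'e^{-ct}$$
for large $C_0$. By Hölder's inequality and (5), $\mathbb P_p^v(X>t)\le C\,\mathbb P_p(X>t)^{1/4}$. ∎

## 4. Resistance to an interior vertex

**Lemma 9.** Let $D_0\supset\dots\supset D_k$ be disks with perimeters $N_i$. For $1\le i\le k$, suppose $\partial D_{i-1}$ and $\partial D_i$ share an arc $T_i$ with $n_i\ge1$ vertices. Put $n_0=N_0$ and $n_{k+1}=1$. Then, for $z\in\partial D_k$,
$$R_{D_0}(\partial D_0,z)\le C\sum_{i=0}^k\Big(X(D_i)+\log\frac{2N_i}{n_i}+\log\frac{2N_i}{n_{i+1}}\Big).$$

*Proof.* Let $T_0$ be an arc containing all vertices of $\partial D_0$, and let $T_{k+1}=\{z\}$. Put $s_i=\lfloor\min(n_i,n_{i+1})/10\rfloor$ for $i\le k$, and $s_{k+1}=0$.

Choose successively arcs $S_i\subset T_i$, each made of three consecutive disjoint arcs $S_i^1,S_i^2,S_i^3$ with $s_i$ vertices. If $s_i=0$, take all three to be the same single vertex. When $n_{i+1}\ge10$, choose $S_{i+1}$ disjoint from $S_i$. This is possible because $\#S_i\le0.3\,n_{i+1}$ and $T_{i+1}\setminus S_i$ has at most two components.

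For $i=0,\dots,k$ in turn, list the paths in $D_i$ from $S_i^1$ to $S_i^3$, then the paths in $D_i$ from $S_i^2$ to $S_{i+1}^2$. Paths from consecutive families either share an endpoint or have interlaced endpoints on the boundary of a disk containing both. So Lemma 3 applies.

Bound each term by Corollary 8. Each $S_i^a$ has at least $\min(n_i,n_{i+1})/20$ vertices, and $N_i/n_{i+2}\le(N_i/n_{i+1})(N_{i+1}/n_{i+2})$. This gives the stated sum. ∎

**Proposition 10.** For $p\ge2$ and $L=\log p$,
$$\mathbb E_p^v\big[(R_D(v,\partial D)-CL)_+^2\big]\le CL.$$

*Proof.* **Step 1: stages.** We peel towards $v$ in stages, rooting each hole by a fixed rule. Consider a stage started from a disk $D_0$ of half-perimeter $q$. Write $D_t$ and $p_t$ for the disk and its half-perimeter after $t$ steps, $\tau$ for the duration, and $q'=p_\tau$.

If $q<100$, the stage is a single step. Otherwise, let $o$ be the root vertex of $D_0$. Always peel an edge at the vertex antipodal to $o$, and stop when $|p_t-q|\ge q/100$.

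A step from half-perimeter $a$ to $a'\ge1$ removes an arc of at most $2(a-a')+3$ edges containing the antipode. It therefore preserves the boundary within distance $2a'-a-3$ of $o$. This gives the following fact.

(∗) If $|p_u-p_s|\le x$ for $s\le u\le t<\tau$, the part of $\partial D_s$ within boundary distance $p_s-3x-3$ of $o$ lies in $\partial D_t$.

In particular the rule is well defined, and for $t<\tau$ the boundaries of $D_0$ and $D_t$ share an arc with at least $q$ vertices.

The martingale $p_t$ is bounded by $2q$ during the stage, so $\mathbb Eq'=q$. Hence
$$\mathbb E\sqrt{q'/q}=1-\tfrac12\mathbb E\big(\sqrt{q'/q}-1\big)^2\le\theta$$
for a universal $\theta<1$. Let $q_j$ be the half-perimeter after $j$ stages, and let $\nu=\min\{j:q_j=0\}$. Then
$$\mathbb P(\nu>j)\le\mathbb E\sqrt{q_j}\le\theta^j\sqrt p. \tag{16}$$

**Step 2: an intermediate disk.** The first and last disks of a stage may have no boundary in common, so we insert a disk between them.

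For $x\in\{0,1,2,4,\dots\}$ with $x\le q$, define the *$x$-grid* as follows. Put $t_0=0$, and let $t_{i+1}$ be the first $t>t_i$ with $|p_t-p_{t_i}|\ge x$. The expected number of grid times before $\tau$ is at most $Cq^2/(x+1)^2$. This follows from orthogonality of martingale increments. For $x=0$ we also use that each step has conditional variance at least $c$, by (8).

Take the largest such $x$ with $x\le q'/100$, and let $\sigma$ be the last time of the $x$-grid before $\tau$. We claim that, if $q'>0$, then $\partial D_\sigma$ and $\partial D_\tau$ share an arc with at least $c(q'+1)$ vertices.

Indeed, $\partial D_{\tau-1}$ and $\partial D_\tau$ share a nonempty arc with at least $2q'-3$ edges. This settles the case $\sigma=\tau-1$, which includes $x=0$. Otherwise $q'\ge100$, and by (∗) all of $\partial D_{\tau-1}$ outside an arc of $8x+6$ edges lies in $\partial D_\sigma$. So a common arc with at least $q'-4x-5\ge q'/2$ edges remains.

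If $q'=0$, then $\sigma=\tau-1$ and $v$ is within distance $2$ of $\partial D_\sigma$.

Define the cost of the stage by
$$Y=X(D_0)+\Big(X(D_\sigma)-C'\log\frac{4q}{q'+1}\Big)_+ .$$
Grid times are stopping times, so Corollary 8 applies at each of them. Also $q'+1\le200(x+1)$. For large $C'$, a union bound over $x$ and over grid times gives
$$\mathbb P_q^v(Y>t)\le Ce^{-ct}\sum_x\Big(\frac q{x+1}\Big)^{2-cC'}\le Ce^{-ct}.$$

Let $Y_j$ be the cost of the stage starting at $q_j$. Apply Lemma 9 to the disks $D_0,D_\sigma$ of all the stages. The logarithms telescope, and we get
$$R_D(v,\partial D)\le2+C\sum_{j<\nu}\Big(Y_j+\log\frac{4q_j}{q_{j+1}+1}\Big)\le CL+C\sum_{j<\nu}(1+Y_j). \tag{17}$$

**Step 3: decorrelation.** Put $\widetilde Y_j=Y_j-\mathbb E[Y_j\mid q_j]$ for $j<\nu$, and $\widetilde Y_j=0$ otherwise. Let $U_j(D)$ be the average of $\widetilde Y_j(D,v)$ over the inner vertices $v$ of $D$.

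Under the unmarked law $\mathbb P_p$, run $j$ stages without discarding any hole, continuing in each hole as though it contained $v$. This is a Markovian exploration. It leaves holes $h$ of half-perimeters $p_h$, containing independent Boltzmann disks. We have
$$\sum_v\widetilde Y_j(D,v)=\sum_h\zeta_h,\qquad \zeta_h=\sum_{v\text{ inner in }h}\widetilde Y_0(h,v).$$
Given the exploration, the $\zeta_h$ are independent and centred. By Hölder's inequality and (5), a hole of half-perimeter $q$ satisfies
$$\mathbb E|\zeta_h|^{5/4}\le\mathbb E_q[m]\;\mathbb E_q^v\big[m^{1/4}|\widetilde Y_0|^{5/4}\big]\le Cq^{5/2}.$$
By (5) and (16),
$$\mathbb E_p\sum_hp_h^{5/2}\le C\,\mathbb E_p\sum_hm(h)\sqrt{p_h}=C\,\mathbb E_p[m]\;\mathbb E_p^v\sqrt{q_j}\le Cp^{5/2}\theta^j.$$
The von Bahr–Esseen inequality [vBE] gives $\mathbb E|\sum\zeta_h|^{5/4}\le2\sum\mathbb E|\zeta_h|^{5/4}$ for independent centred variables. Therefore
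$$\mathbb E_p^v|U_j|=\frac{\mathbb E_p|\sum_h\zeta_h|}{\mathbb E_pm}\le C\theta^{4j/5}.$$
The fourth moment of $U_j$ is bounded, by Jensen's inequality. Interpolation gives $\mathbb E_p^vU_j^2\le Ce^{-cj}$, uniformly in $p$.

The variable $\widetilde Y_0$ is determined by the unmarked disk and the first stage. Given these, if $\nu>1$, the vertex $v$ is uniform among the inner vertices of the remaining disk $D'$. Thus
$$|\mathbb E\widetilde Y_0\widetilde Y_{j+1}|=|\mathbb E[\widetilde Y_0U_j(D');\nu>1]|\le Ce^{-cj}.$$
By the Markov property, $|\mathbb E\widetilde Y_i\widetilde Y_j|\le Ce^{-c|i-j|}$ for all $i,j$.

Choose $k\le CL$ with $\theta^k\sqrt p\le1$. In the last sum of (17), the terms with $j\ge k$ have total $L^2$ norm at most $C$, by (16). The other terms sum to at most $Ck+\sum_{j<k}\widetilde Y_j$, and $\mathbb E(\sum_{j<k}\widetilde Y_j)^2\le Ck$. ∎

## 5. Comparison with a bounded-degree network

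### 5.1 Stars and rings

We attach two networks to a disk $D$, and call their edges *links*. Both have one node for each edge of $D$.

- The *star network* $\mathsf S$ also has a node for each vertex $x$, linked to the edges at $x$. It is $D$ with every edge subdivided.
- The *ring network* $\mathsf O$ has one link for each inner corner, joining the two edges of that corner. It is planar, with degrees at most $4$.

In both networks, each link belongs to one vertex of $D$.

Let $A,B$ be disjoint nonempty sets of edges. Write $V(A)$ for the endpoints of the edges of $A$, and $A^\circ$ for the white ones. For $\mathsf N\in\{\mathsf S,\mathsf O\}$, let $R_{\mathsf N}=R_{\mathsf N}(A,B)$. Let $\mathcal E_x^{\mathsf N}$ be the energy of the potential from $A$ to $B$ on the links belonging to $x$. Then $R_{\mathsf N}=\sum_x\mathcal E_x^{\mathsf N}$. Put
$$W_{\mathsf N}=\sum_x\deg(x)^2\,\mathcal E_x^{\mathsf N}.$$
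The following bounds are deterministic:
$$R_{\mathsf S}\le2R_D(V(A),V(B))+2, \tag{18}$$
$$R_D(A^\circ,B^\circ)\le2R_{M(D)}(A^\circ,B^\circ)\le4R_{\mathsf O}, \tag{19}$$
$$R_{\mathsf O}\le W_{\mathsf S},\qquad R_{\mathsf O}^2\le R_{\mathsf S}W_{\mathsf O}. \tag{20}$$

Inequality (18) follows from (1) and (2).

For (19), the squared increment along a diagonal is at most the sum of the squared increments along the four sides of its face. So $\mathcal E_{M(D)}\le2\mathcal E_D$. Next, a function on white vertices defines a function on edges, through their white endpoints. The energy of the latter in $\mathsf O$ is twice the energy of the former in $M(D)$.

For the first part of (20), reroute the current through each star along the ring of the same vertex. For the second, extend the potential of $\mathsf O$ to each vertex by its value at one incident edge. In both cases, by Cauchy–Schwarz, the energy at $x$ is multiplied by at most $\deg(x)^2$.

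We work with $p\ge2$ in one of two settings.

- **(B)** The law is $\mathbb P_p$, and $A,B$ are sets of boundary edges at fixed positions.
- **(I)** The law is $\mathbb P_p^e$, $A=\{e\}$, and $B$ is the set of all boundary edges.

**Proposition 11.** There is a universal $C_1$ such that the following holds in both settings. Let $\mathsf N,\mathsf N'\in\{\mathsf S,\mathsf O\}$, let $\phi:\mathbb R\to[0,1]$ be $\lambda$-Lipschitz, and put $\Phi=\phi(R_{\mathsf N'})$. Then
$$\mathbb E[\Phi W_{\mathsf N}]\le C_1\mathbb E[(\Phi+\lambda)R_{\mathsf N}]+C_1.$$

The proof replaces the neighbourhood of a high-degree vertex by a typical patch of the same perimeter. This gains an exponential factor in probability and distorts the energy only polynomially.

### 5.2 Replacing a patch

For a patch $F$, put $\Delta_F=\sum_{x\in\partial F}\deg_F(x)$. The *ports* of $\mathsf N(F)$ are its nodes that correspond to edges or vertices of $\partial F$. The *rim* consists of the links of $\mathsf N(F)$ that belong to vertices of $\partial F$. The rim is connected and has at most $\Delta_F$ links. It contains every port, and every link of $\mathsf N(F)$ at a port.

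**Lemma 12.** Suppose no edge of $A\cup B$ is an inner edge of the patch $F$. Replace $F$ by a nontrivial disk $H$ of the same perimeter. Let $g,g'$ be the old and new potentials in $\mathsf N$, and $R,R'$ the old and new resistances. Then
$$\mathcal E_{\mathsf N(F)}(g)\le4\Delta_F\Delta_H^3\,\mathcal E_{\mathrm{rim}(H)}(g'),\qquad |R-R'|\le2\Delta_F^2\Delta_H^2.$$

*Proof.* For a function $u$ on the ports, let $T_F(u)$ be the least energy of an extension to $\mathsf N(F)$. We also write $T_F$ for the associated bilinear form. Let $\operatorname{osc}u$ be the oscillation over the ports.

Every extension has energy at least $(\operatorname{osc}u)^2/\Delta_F$ on the rim. Extending by a constant gives $T_F(u)\le\Delta_F(\operatorname{osc}u)^2$. The same holds for $H$. So $T_F$ and $T_H$ are within a factor $K=\Delta_F\Delta_H$ of each other.

Let $u,u'$ be the restrictions of $g,g'$ to the unchanged part of the network, including the ports. For any $f$ on that part that is constant on $A$ and on $B$,
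$$\mathcal E_{\rm out}(u,f)+T_F(u,f)=f(B)-f(A)=\mathcal E_{\rm out}(u',f)+T_H(u',f).$$
Taking $f=u-u'$ gives
$$T_F(u)+T_H(u')\le T_F(u,u')+T_H(u,u')\le2\sqrt{K\,T_F(u)T_H(u')}.$$
So $T_F(u)\le4KT_H(u')\le4K\Delta_H^2\mathcal E_{\mathrm{rim}(H)}(g')$. This is the first claim.

Taking $f=u'$ on the left and $f=u$ on the right gives $R'-R=T_F(u,u')-T_H(u,u')$. By (1), $\operatorname{osc}u\le\Delta_F$ and $\operatorname{osc}u'\le\Delta_H$. The second claim follows. ∎

For a vertex $x$, let $F(x)$ be the patch obtained by filling the set of inner faces at $x$. It contains all links belonging to $x$.

Let $\mathcal F_k$ be the set of marked disks of half-perimeter $k$ in which every boundary edge is a side of an inner face at the origin $x$ of the mark. Each $F(x)$, marked at an edge out of $x$, lies in some $\mathcal F_k$. Put $\Lambda_F=\Delta_F+\deg_F(x)$.

**Lemma 13.** $\displaystyle\pi_k\sum_{F\in\mathcal F_k}w(F)\,|F|\,\Lambda_F^5\le Ce^{-ck}$.

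*Proof.* First consider those $F$ in which $x$ is an inner vertex. If such an $F$ occurs at the root of the UIPQ, it equals $F(\rho)$, and $2k\le4\deg\rho$. By (9), this part of the sum is at most
$$\mathbb E_\infty\big[|F(\rho)|\,\Lambda_{F(\rho)}^5;\ \deg\rho\ge k/2\big].$$
By Hölder's inequality, it suffices to show that $\Lambda_{F(\rho)}$ has all moments and that $|F(\rho)|\in L^{4/3}$.

Let $s(e)$ be the sum of the degrees at the four corners of the face to the left of $e$. Then $\Delta_{F(\rho)}\le\sum_{e\text{ out of }\rho}s(e)$. Let $e_0$ be the root edge. Re-rooting invariance and the exponential degree tail give
$$\mathbb E_\infty\Delta_{F(\rho)}^j\le\mathbb E_\infty[\deg(\rho)^js(e_0)^j]<\infty.$$
The components added when filling are patches of total perimeter at most $4\deg\rho$. By (9), given the rest of $F(\rho)$, they are Boltzmann disks conditioned to be nontrivial. So (5) gives $\mathbb E_\infty|F(\rho)|^{4/3}\le C\,\mathbb E_\infty\deg(\rho)^{8/3}<\infty$.

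If $x\in\partial F$, glue a new face along the two boundary edges at $x$. The result lies in $\mathcal F_k$ and has $x$ as an inner vertex. This operation is at most $2k$-to-one, divides $w$ by $12$, and divides $\Lambda$ by at most $2$. So this case reduces to the first. ∎

**Lemma 14.** There are families $\mathcal H_k$ of marked disks of half-perimeter $k$ with the following properties.

1. $\Delta_H\le Ck^3$ for $H\in\mathcal H_k$, and $\pi_k\sum_{H\in\mathcal H_k}w(H)\ge c$.
2. In any disk, an oriented edge is the mark of at most one patch from $\mathcal H_k$.
3. In any disk, a link lies in the rim of at most $C\exp(Ck^{9/10})$ marked patches from $\mathcal H_k$.

*Proof.* For bounded $k$, take any single marked disk. For large $k$, take the possible values of $K_k$ that have at most $k^3$ faces and whose boundary vertices are all within internal distance $k^{4/5}$ of $\rho$.

By (11) and (5), $\mathbb P_\infty(|K_k|>k^3)\to0$. With probability tending to one, the ball of radius $k^{4/5}-2$ has more than $4k^3$ vertices. So (10) gives $\mathbb P_\infty(K_k\in\mathcal H_k)\to1$. This proves property 1.

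Property 2 holds because the growth procedure recovers the patch from its mark.

For property 3, the mark can be reached from any rim link by a path of at most $k^{4/5}+1$ edges in the patch. Each successive edge is specified by a signed number of turns inside the patch, of absolute value at most $4k^3$. So there are at most $(9k^3)^{k^{4/5}+1}$ possible marks. ∎

**Proof of Proposition 11.** Fix a boundary edge of each marked disk by convention. A *frame* $\Omega$ is what remains of the ambient rooted disk when the interior of a patch is erased, together with a chosen edge of the hole. Gluing in a marked disk $F$ of the right perimeter gives a disk $\Omega[F]$ of weight $w(\Omega)w(F)$. For fixed $F$, this is a bijection from frames to disks with a chosen occurrence of $F$.

By Lemma 14(1) and (2), frames with a hole of half-perimeter $k$ have total weight at most
$$C\pi_kZ_p\,\mathbb E_p\#\{\text{edges}\}\le C\pi_kZ_pp^2.$$
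Lemma 13 then gives
$$\mathbb E_p\sum_x\deg(x)^3|F(x)|\le Cp^2. \tag{21}$$

In setting (I), call $x$ *exceptional* if $e$ is an inner edge of $F(x)$. By (1), $\mathcal E_x^{\mathsf N}\le\deg x$. So by (21), exceptional vertices contribute at most $C$ to $\mathbb EW_{\mathsf N}$. In setting (B), no vertex is exceptional.

For the other vertices, let frames also carry $A$ and $B$. Let $Z$ be the normalising constant of the law. These vertices contribute to $\mathbb E[\Phi W_{\mathsf N}]$ at most
$$\frac1Z\sum_k\sum_\Omega\sum_{F\in\mathcal F_k}w(\Omega)w(F)\,\Lambda_F^2\,\big(\Phi\,\mathcal E_{\mathsf N(F)}\big)(\Omega[F]).$$
Here each energy is that of the potential of the indicated disk. By Lemma 12, for every $H\in\mathcal H_k$,
$$\big(\Phi\,\mathcal E_{\mathsf N(F)}\big)(\Omega[F])\le Ck^{15}\Lambda_F^3\,\big((\Phi+\lambda)\mathcal E_{\mathrm{rim}(H)}\big)(\Omega[H]).$$
Average over $H$ with probabilities proportional to $w(H)$. These probabilities are at most $C\pi_kw(H)$. Summing over $F$ with Lemma 13 gives the bound
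$$C\sum_kk^{15}e^{-ck}\,\frac1Z\sum_\Omega\sum_{H\in\mathcal H_k}w(\Omega[H])\big((\Phi+\lambda)\mathcal E_{\mathrm{rim}(H)}\big)(\Omega[H]).$$
By Lemma 14(3), this is at most
$$C\sum_kk^{15}e^{-ck+Ck^{9/10}}\;\mathbb E[(\Phi+\lambda)R_{\mathsf N}].$$
The series converges. ∎

Taking $\Phi=1$ and $\lambda=0$, and using (20), we obtain in both settings
$$\mathbb ER_{\mathsf O}\le C_1(\mathbb ER_{\mathsf S}+1). \tag{22}$$

**Proof of Theorem 2(2).** Combining (19), (22), (18) and Theorem 2(1) gives $\mathbb ER\le C\log(2/\delta)$. By planar duality [BL, §2], $1/R$ is the resistance between the black vertices of the other two arcs in the map of black diagonals. The same bound applies to it. ∎

### 5.3 Bounds with high probability

Label the boundary vertices $u_i$ in order, with root edge $u_0u_1$. For $n\ge2$ and $p\ge2n$, let **(B$_n$)** be setting (B) in which $A$ is the root edge and $B$ is the set of edges of the arc from $u_n$ to $u_{-n}$ that avoids $u_0$.

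**Proposition 15.** Put $L=\log n$ in (B$_n$) and $L=\log p$ in (I). In both settings,
$$\mathbb ER_{\mathsf O}\le CL,\qquad\mathbb P(R_{\mathsf O}>CL)\le CL^{-1/2}.$$
In setting (I), also $\mathbb P(R_{\mathsf S}<cL)\le C/L$.

*Proof.* **Upper bounds.** There is a constant $C_2$ with
$$\mathbb E(R_{\mathsf S}-C_2L)_+\le C\sqrt L. \tag{23}$$
In (B$_n$), this follows from (18) and Proposition 7. In (I), every nondecreasing $f$ with $f(0)=0$ satisfies
$$\mathbb E_p^ef\big(R_D(V(e),\partial D)\big)\le C\,\mathbb E_p^v\big[\deg(v)f\big(R_D(v,\partial D)\big)\big].$$
By (21), $\mathbb E_p^v\deg(v)^2\le C$. So (23) follows from (18), Cauchy–Schwarz and Proposition 10.

Now (22) gives $\mathbb ER_{\mathsf O}\le CL$. Put $t=(C_1C_2+1)L$ and $\Phi=\phi(R_{\mathsf O})$, where $\phi$ rises linearly from $0$ at $t$ to $1$ at $t+L$. By (20), Proposition 11 and (23),
$$t\,\mathbb E\Phi\le\mathbb E[\Phi W_{\mathsf S}]\le C_1C_2L\,\mathbb E\Phi+C\sqrt L.$$
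Hence $\mathbb P(R_{\mathsf O}>t+L)\le\mathbb E\Phi\le CL^{-1/2}$.

**Lower bound.** We may assume $p$ is large. Let $k=\lfloor\sqrt p\rfloor$. Each node of $B$ has degree $2$ in $\mathsf O$. Make it the root of a complete binary tree with $O(k)$ leaves, taking at least twice as many leaves as the size bound in the lemma of [GN]. The enlarged network is planar, has degrees at most $4$, and has $O(p^{3/2})$ new nodes.

Suppose a set $U$ as in that lemma exists for the node $e$. At least half the leaves of each tree lie outside $U$. The unit flow from the root of a tree to the uniform measure on these leaves has energy at most $\sum_{i\ge1}2^i(2\cdot2^{-i})^2=4$. Continue the unit current from $e$ to $B$ by these flows. This shows that $c\log k\le R_{\mathsf O}+4$.

Under $\mathbb P_p$, the expected number of nodes with no such $U$ is at most $Cp^2k^{-1/3}\log k$. So for some $c_0>0$, the event $G=\{R_{\mathsf O}\ge c_0L\}$ satisfies $\mathbb P_p^e(G^c)\le Cp^{-1/7}$.

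Put $\varepsilon=c_0/(4C_1)$ and $\Phi=\phi(R_{\mathsf S})$, where $\phi$ falls linearly from $1$ at $\varepsilon L$ to $0$ at $2\varepsilon L$. On $G\cap\{\Phi>0\}$, (20) gives $W_{\mathsf O}\ge2C_1R_{\mathsf O}$. By Proposition 11 and the bound $\mathbb ER_{\mathsf O}\le CL$,
$$2C_1\mathbb E[\Phi R_{\mathsf O};G]\le C_1\mathbb E[\Phi R_{\mathsf O};G]+C_1c_0L\,\mathbb P(G^c)+C.$$
Thus $c_0L\,\mathbb E[\Phi;G]\le C$, and so $\mathbb P(R_{\mathsf S}\le\varepsilon L)\le C/L$. ∎

## 6. Proof of Theorem 1

The resistances below are nondecreasing in the radius, and our failure probabilities are $O((\log r)^{-1/2})$. These are summable along $r=2^{2^j}$. Borel–Cantelli and monotonicity then give almost sure bounds for all large $r$, at the cost of a factor $2$.

We use that $M(Q)$ is connected whenever $Q$ has a simple boundary [BL, §1.3].

### The plane: upper bounds

Let $p=r^6$, $K=K_p$ and $G_r=\{d_p>2r\}$. By (10),
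$$\mathbb P_\infty(G_r^c)\le\mathbb P_\infty(\#B_{2r+2}\ge2p)\le Cr^{-2}.$$
On $G_r$, the balls of radius $r$ in the UIPQ and UIPM lie strictly inside $K$. The outside of $K$, together with $\partial K$, is infinite and connected in both graphs. So both hulls also lie strictly inside $K$. By (19), both values of $R_r$ are then at most
$$2R_{M(K)}(\rho,(\partial K)^\circ).$$

When $K$ is a patch of a disk $D$ in setting (I), this quantity is at most $2R_{M(D)}(\rho,(\partial D)^\circ)\le4R_{\mathsf O}$. Off $G_r$ we use $R_r\le r+1$. By (11) and Proposition 15, both graphs satisfy
$$\mathbb ER_r\le C\log r,\qquad\mathbb P(R_r>C\log r)\le C(\log r)^{-1/2}.$$

### The plane: lower bounds

Keep $p=r^6$, with $r$ large. Let $E_r$ be the event that the root edge, or the marked edge in a disk, is an inner edge of a patch $D'$ with at most $r$ vertices and with $R_{D'}(\rho,\partial D')\ge c\log r$. Here $\rho$ is the origin of that edge.

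Under $\mathbb P^e_p$, peel towards $e$ until the half-perimeter is at most $k=\lfloor r^{1/4}\rfloor$. From half-perimeter $q>k$:

- the next value lies in $[1,k]$ with probability at least $cq^{-2}k^{1/2}$, by (8);
- it lies in $[1,\sqrt k]$ with probability at most $Cq^{-2}k^{1/4}$, by (8);
- it equals $0$ with probability at most $Cq^{-2}$, since $e$ must then be one of at most three edges.

So with probability at least $1-Ck^{-1/4}$ we stop at a half-perimeter $q'\in(\sqrt k,k]$. Given $q'$, the remaining disk $D'$ has law $\mathbb P^e_{q'}$. By (5), it has more than $r$ vertices with probability at most $C(k^2/r)^{1/3}$. Applying (18) and Proposition 15 to $D'$ gives
$$\mathbb P_p^e(E_r^c)\le C/\log r.$$

On $G_r$, any patch that contains $\rho$ and has at most $r$ vertices lies inside $K_p$. So $G_r\cap E_r^c$ is determined by $K_p$. By (11), $\mathbb P_\infty(E_r^c)\le C/\log r$.

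On $E_r$, the connected graphs $D'$ and $M(D')$ lie in the balls of radius $r$ of the UIPQ and UIPM respectively. Hence $R_r(\mathrm{UIPQ})\ge R_{D'}(\rho,\partial D')$. By (19),
$$R_r(\mathrm{UIPM})\ge R_{M(D')}(\rho,(\partial D')^\circ)\ge\tfrac12R_{D'}(\rho,\partial D').$$
This gives both lower bounds, almost surely and in expectation.

### The half-plane: upper bound

The map $H_\infty$ is the local limit of $\mathbb P_p$. It is one-ended and invariant under translation of the root. The infinite hole left by a stopped peeling exploration again has the law of $H_\infty$ [BL, §1.2].

Let $\mathcal R_{n,h}$ be the resistance in $M(H_\infty)$ from $u_0$ to the white vertices of
$$\{u_i:|i|\ge n\}\cup(H_\infty\setminus B_h(H_\infty)).$$
Put $\mathcal R_n=\sup_h\mathcal R_{n,h}$. Each $\mathcal R_{n,h}$ is a local function of the map, and it is nondecreasing in $n$ and $h$. By (19), its analogue in a disk is at most $2R_{\mathsf O}$ in setting (B$_n$).

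Let $p\to\infty$ in Proposition 15, and then let $h\to\infty$. This gives $\mathbb P(\mathcal R_n>C\log n)\le C(\log n)^{-1/2}$. Therefore, almost surely,
$$\mathcal R_n\le C\log n\quad\text{for all large }n. \tag{24}$$

It remains to relate $n$ to the radius. Start with the active arc $I_0=\{u_0\}$. Given $I_j$, peel at its vertices until none of them lies on the infinite hole. Call that hole $H^{(j+1)}$ and its active arc $I_{j+1}$. The arcs $I_0,\dots,I_k$ are disjoint, and each separates $u_0$ from $H^{(k)}$. So $H^{(k)}$ is at distance at least $k$ from $u_0$.

Suppose that in one layer the right end of the active arc advances by more than $x$. Then some face touches both a boundary vertex at or to the left of that end and a boundary vertex more than $x$ steps to its right. By (7) and Fatou's lemma, this has probability at most
$$C\sum_{i\ge0,\ i'>x}(i+i')^{-5/2}\le Cx^{-1/2}.$$
The same holds on the left. Take $x=k^6$. With probability at least $1-Ck^{-2}$, the hole $H^{(k)}$ contains every $u_i$ with $|i|\ge k^7$. Almost surely, this holds for all large $k$.

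Let $\rho$ be the root of the UIHPM, and take $k=3r$. For large $r$ we have $k>2r+d_{H_\infty}(u_0,\rho)$. The infinite connected graph $M(H^{(k)})$ then avoids the ball of radius $r$ of the UIHPM. For large $h$, it contains the whole target set of $\mathcal R_{k^7,h}$.

Contract each finite piece of $M(H_\infty)$ to its point of attachment on the UIHPM. This sends $u_0$ to $\rho$. It sends $M(H^{(k)})$ outside $B_r^\bullet$, because each attachment point involved is joined to infinity without meeting the ball. Contraction does not increase resistance, so (24) gives
$$R_r(\mathrm{UIHPM})\le\mathcal R_{(3r)^7}\le C\log r$$
for all large $r$. Together with the lower bound of [BL], this completes the proof of Theorem 1. ∎

## References

- [AC] O. Angel, N. Curien, *Percolations on random maps I: half-plane models*, Ann. Inst. H. Poincaré Probab. Stat. 51 (2015).
- [BC] I. Benjamini, N. Curien, *Simple random walk on the uniform infinite planar quadrangulation: subdiffusivity via pioneer points*, Geom. Funct. Anal. 23 (2013).
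- [BDG] M. Biskup, J. Ding, S. Goswami, *Return probability and recurrence for the random walk driven by two-dimensional Gaussian free field*, arXiv:1611.03901.
- [BF] O. Bernardi, É. Fusy, *Bijections for planar maps with boundaries*, J. Combin. Theory Ser. A 158 (2018); arXiv:1510.05194.
- [BL] T. Budzinski, T. Lehéricy, *Recurrence of the uniform infinite half-plane map via duality of resistances*, Ann. Probab. 50 (2022); arXiv:1912.08790.
- [CD] P. Chassaing, B. Durhuus, *Local limit of labeled trees and expected volume growth in a random quadrangulation*, Ann. Probab. 34 (2006).
- [Cu] N. Curien, *A glimpse of the conformal structure of random planar maps*, Comm. Math. Phys. 333 (2015).
- [GM] E. Gwynne, J. Miller, *Random walk on random planar maps: spectral dimension, resistance, and displacement*, arXiv:1711.00836.
- [GN] O. Gurel-Gurevich, A. Nachmias, *Recurrence of planar graph limits*, Ann. of Math. 177 (2013); arXiv:1206.0707.
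- [H] N. Holden, *The Tutte embedding of tree-weighted planar maps converges to Liouville quantum gravity*, arXiv:2610.10501.
- [LM] J.-F. Le Gall, L. Ménard, *Scaling limits for the uniform infinite quadrangulation*, Illinois J. Math. 54 (2010).
- [Me] L. Ménard, *The two uniform infinite quadrangulations of the plane have the same law*, Ann. Inst. H. Poincaré Probab. Stat. 46 (2010).
- [MN] L. Ménard, P. Nolin, *Percolation on uniform infinite planar maps*, Electron. J. Probab. 19 (2014).
- [O1] OpenAI, *Random walks on critical FK–Ising maps and Liouville Brownian motion*, preprint (2026), github.com/openai/math.
- [O2] OpenAI, *A linear clock for random walk on tree-weighted planar maps*, preprint (2026), same repository.
- [O3] OpenAI, *Canonical conformal limits of subcritical FK planar maps*, preprint (2026), same repository.
- [vBE] B. von Bahr, C.-G. Esseen, *Inequalities for the rth absolute moment of a sum of random variables, 1 ≤ r ≤ 2*, Ann. Math. Statist. 36 (1965).

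Section and statement numbers for [BF], [BL] and [GN] refer to the arXiv versions.
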